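# Katok's entropy conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed negatively curved Riemannian 3-manifold whose Liouville measure has maximal entropy has constant curvature. In higher dimensions we prove that the Liouville measure cannot have maximal entropy if the pairwise sums of its positive Lyapunov exponents are distinct.

## 1. Introduction

Let $M$ be a closed connected $C^\infty$ Riemannian $n$-manifold of negative sectional curvature. Let $\varphi_t$ be the geodesic flow on $X=SM$, and let $\mu$ be the Liouville probability measure. Katok conjectured in 1982 that $h_\mu=h_{\rm top}$ only if $M$ is locally symmetric [Ka].

**Previous results.** Katok proved this for surfaces, and for metrics conformal to a locally symmetric one. The surface case was extended to Anosov flows on three-dimensional phase spaces by Foulon [Fo2] and by De Simoi, Leguil, Vinhage and Yang [DLVY]. For $n\ge3$, Flaminio [Fl] proved an infinitesimal version at real hyperbolic metrics. Humbert [Hu] proved the conjecture in a neighbourhood of each real or complex hyperbolic metric. To my knowledge it was open in every dimension $n\geq 3$.

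**Theorem A.** *If $n=3$ and $h_\mu=h_{\rm top}$, then $M$ has constant curvature.*

**Theorem B.** *Let $n\ge3$, and let $\lambda_1\le\dots\le\lambda_{n-1}$ be the positive Lyapunov exponents of $\mu$. If the numbers $\lambda_i+\lambda_j$, $i\le j$, are pairwise distinct, then $h_\mu<h_{\rm top}$.*

Neither theorem assumes pinching or closeness to a symmetric metric. We do not settle the full conjecture for $n\ge4$.

Hamenstädt [Ha, Theorem B] proved that a $C^2$ Anosov splitting forces $h_\mu=h_{\rm top}$. Theorem A therefore gives the following, which was known under much higher regularity [FK, BFL] or near a hyperbolic metric [Hu].

**Corollary C.** *A closed negatively curved 3-manifold with $C^2$ Anosov splitting has constant curvature.*

**Method.** We adapt the strategy that Connell, Nguyen and Spatzier [CNS] used for hyperbolic rank rigidity. They use the symplectic form to transfer regularity between dual invariant bundles. They then apply measurable normal forms on almost every unstable leaf, and reach an impossible foliation of the sphere at infinity, following Foulon [Fo1].

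Here the entropy hypothesis makes the stable and unstable volume elements symplectically dual. Normal forms isolate the leading nonsmooth parts of $E^s$ and $E^u$, and the duality forces these parts to be orthogonal. This proves Theorem B. In dimension three, the one remaining case produces an impossible foliation at infinity.

The normal forms in §3 are a version of those in [Me, KS]. The dichotomy between smooth and rough invariant sections is inspired by the templates of Tsujii and Zhang [TZ] and of Eskin, Potrie and Zhang [EPZ]. We prove the versions we need. Beyond standard hyperbolic dynamics [FH], the proofs of Theorems A and B use one external result.

**Rigidity theorem** [BFL, BCG]. *If $n\ge3$ and $E^s,E^u$ are $C^\infty$, then $M$ is locally symmetric.*

## 2. Setting

Assume from now on that $n\geq3$ and $h_\mu=h_{\rm top}=h$. Put $d=n-1$. Passing to a double cover, assume $M$ is oriented.

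Let $\theta$ be the contact form and $\omega=d\theta$. Then $\ker\theta=E^u\oplus E^s$ is a Lagrangian splitting. The flip $\iota(v)=-v$ preserves $\mu$, reverses the flow, and exchanges $E^u$ and $E^s$.

The strong foliations $W^u,W^s$ and the weak foliations $W^{cu},W^{cs}$ have uniformly smooth leaves with continuously varying jets. Their tangent bundles are Hölder. They are absolutely continuous, with positive continuous holonomy Jacobians. Fix $c>0$ smaller than the uniform contraction rate on $E^s$. For some $A$ we have $\|D^j\varphi_t\|\le C_je^{Aj|t|}$ for all $j\geq1$.

Let $W^u_r(p)$ be the leafwise ball of radius $r$, and put
$$B_t(p)=\varphi_{-t}W^u_1(\varphi_tp).$$
These sets decrease with $t$ and have diameter $O(e^{-ct})$. For $q\in W^s(p)$, let $H_q$ be the weak stable holonomy from a neighbourhood of $p$ in $W^u(p)$ to $W^u(q)$.

We write $O^*(e^{\gamma t})$ for a quantity bounded by $e^{\gamma t+o(t)}$ as $t\to\infty$. A *block* is a set of measure greater than $1/2$ on which the measurable bounds under discussion are uniform. Blocks of measure arbitrarily close to 1 exist by the theorems of Lusin and Egorov. By Birkhoff's theorem, two typical orbits visit a given block simultaneously at some time $t+o(t)$, which may be chosen on either side of $t$. The same holds for negative times.

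### The entropy hypothesis

The measure $\mu$ is the equilibrium state of minus the infinitesimal unstable Jacobian. By hypothesis it is also the equilibrium state of $0$. So this Jacobian is Hölder cohomologous to $h$ [FH]. Equivalently, there is a nowhere zero Hölder section $a$ of $\Lambda^dE^u$ with
$$D\varphi_t\,a=e^{ht}\,a\circ\varphi_t .$$

The ratio of the norms of $a$ at two points of an unstable leaf is the usual convergent product of ratios of Jacobians. Hence $a$ is uniformly smooth along $W^{cu}$.

Put $b=\iota_*a$, a section of $\Lambda^dE^s$. By the same product formula, the densities dual to $b$ are, up to a constant on each leaf, the conditional measures of $\mu$ on stable leaves. The function $\omega^d(a\wedge b)$ is continuous and invariant, so we may normalize
$$|\omega^d(a\wedge b)|=1. \tag{1}$$

This has the following consequence.

**(D)** *On a local weak unstable leaf, $b(w)$ is, up to sign, a uniformly smooth function of $(w,E^s_w)$.*

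### Charts

At $p\in X$ use a chart $(x,u)\in\mathbb R^{d+1}\times\mathbb R^d$ with $W^{cu}_{\rm loc}(p)=\{u=0\}$ and $W^s_{\rm loc}(p)=\{x=0\}$. For $\eta\in W^{cu}_{\rm loc}(p)$ write
$$W^s_{\rm loc}(\eta)=\{(Y(u,\eta),u)\},\qquad Y(0,\eta)=\eta .$$
Let $\rho(u,\eta)\,du$ be the density dual to $b$ on this leaf.

## 3. The rough part of an invariant section

Let $\mathcal Y\to X$ be a smooth fibre bundle with a smooth flow $\Phi_t$ covering $\varphi_t$. Let $\sigma$ be a continuous invariant section, and let $V(p)$ be the vertical tangent space at $\sigma(p)$. Assume that $D\Phi_{-t}$ contracts $V$ uniformly at a rate greater than $c$. Write $V=\bigoplus V_\chi$ for the Oseledets splitting.

Let $Z_p$ be the set of points of $\mathcal Y|_{W^u(p)}$ that are backward asymptotic to $\sigma(p)$. It is an open neighbourhood of $\sigma(W^u(p))$. In uniform charts centred on $\sigma$, the maps $\Phi_{-t}:Z_p\to Z_{\varphi_{-t}p}$ are compositions of uniform contractions. So on a ball of fixed radius,
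$$\|\Phi_{-t}\|_{C^k}\le C_ke^{-ct}\quad\text{for every }k. \tag{2}$$

**Lemma 1.** *For almost every $p$ there are finite-dimensional normed spaces $\mathcal P_\chi(p)\subset C^\infty(Z_p)$ of functions vanishing at $\sigma(p)$. They are measurable in $p$, are indexed by a locally finite set of $\chi>0$, and satisfy:*

1. *The map $z\mapsto z\circ\Phi_t$ takes $\mathcal P_\chi(p)$ onto $\mathcal P_\chi(\varphi_{-t}p)$. For $z\ne0$, $\|z\circ\Phi_t\|=e^{\chi t+o(|t|)}$ as $t\to\pm\infty$.*
2. *Every finite jet at $\sigma(p)$ is the jet of a constant plus an element of $\sum_\chi\mathcal P_\chi(p)$. The covectors $dz|_V$, $z\in\mathcal P_\chi(p)$, form the summand $V_\chi^*$ of $V^*$.*
3. *If $z\in\mathcal P_\chi(p)$, then $z\circ\sigma=O^*(e^{-\chi t})$ on $B_t(p)$.*

*Proof.* Fix $D$ with $Dc>\chi$. Apply Oseledets' theorem to the cocycle $j\mapsto j\circ\Phi_t$ on $D$-jets of functions vanishing at $\sigma(p)$.

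For a jet $j$ of exponent $\chi$, let $P_t$ be the polynomial representing $j\circ\Phi_t$ in the chart at $\sigma(\varphi_{-t}p)$. For $0\le s\le1$, the function $P_{t+s}\circ\Phi_{-s}-P_t$ has zero $D$-jet and $C^k$ norm $O^*(e^{\chi t})$. By (2), its composition with $\Phi_{-t}$ has $C^k$ norm $O^*(e^{(\chi-(D+1)c)t})$. Thus
$$z=\lim_{t\to\infty}P_t\circ\Phi_{-t}$$
exists in every $C^k$ and has jet $j$. The construction is equivariant, and equivariance extends $z$ to $Z_p$. Let $\mathcal P_\chi(p)$ consist of these functions, normed by their jets.

Raising $D$ does not change this space, because the added jets have exponents greater than $\chi$. Statement 1 is now clear. Statement 2 holds because an equivariant linear surjection maps Oseledets spaces onto Oseledets spaces.

For 3, choose a block on which $\sup_{W^u_1(p')}|z'\circ\sigma|\le C\|z'\|$ for all $z'\in\mathcal P_\chi(p')$. Apply this to $z'=z\circ\Phi_{-t'}$ at a visiting time $t'=t-o(t)\le t$. ∎

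Let $\mathcal W$ be a measurable flow-invariant family of properly embedded smooth submanifolds with $p\in\mathcal W(p)\subset W^u(p)$. We will use the whole leaves and, in §6, a family of curves. Put $\mathcal W_t(p)=\mathcal W(p)\cap B_t(p)$. Define
$$\mathcal R_\chi(p)=\{\ell\in V_\chi(p):\ dz(\ell)=0\text{ for all }z\in\mathcal P_\chi(p)\text{ such that }z\circ\sigma\text{ is smooth on }\mathcal W(p)\}.$$
These spaces are measurable and invariant, so their dimensions are almost everywhere constant.

The *order* $\alpha$ of $\sigma$ along $\mathcal W$ is the least $\chi$ with $\mathcal R_\chi\neq0$, or $\infty$ if there is none. We call $\mathcal R=\mathcal R_\alpha$ the *rough space*.

**Lemma 2.** *The following hold for almost every $p$.*

*(a) If $\alpha=\infty$, then $\sigma$ is smooth on $\mathcal W(p)$.*

*(b) If $\alpha<\infty$, there is a smooth section $\sigma^0$ near $p$ in $\mathcal W(p)$ with $\operatorname{dist}(\sigma,\sigma^0)=O^*(e^{-\alpha t})$ on $\mathcal W_t(p)$.*

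*(c) If $\alpha<\infty$ and $\ell\in\mathcal R(p)$, there are an integer $D$ and, for large $t$, finitely supported signed measures $\nu_t$ on $\mathcal W_t(p)$ such that*
$$\|\nu_t\|=O^*(e^{\alpha t}),\qquad |\nu_t(g)|\le e^{-2\alpha t}\|g\|_{C^D},\qquad \nu_t(\Theta\circ\sigma)\to d\Theta(\ell).$$
*Here $\|\nu_t\|$ is the total variation, $g$ is any smooth function on a fixed neighbourhood of $p$, and $\Theta$ is any smooth function near $\sigma(p)$ in $Z_p$.*

We call $(\nu_t)$ a *probe* for $\ell$.

*Proof.* Choose $z_j\in\mathcal P_{\chi_j}(p)$ whose differentials form a basis of $V^*$, with $z_j\circ\sigma$ smooth on $\mathcal W(p)$ whenever $\chi_j<\alpha$. These are fibre coordinates near $\sigma(p)$.

If $\alpha=\infty$, then $\sigma$ is smooth near $p$ in $\mathcal W(p)$. Backward recurrence to a block gives (a).

If $\alpha<\infty$, define $\sigma^0$ by $z_j\circ\sigma^0=z_j\circ\sigma$ for $\chi_j<\alpha$, and $z_j\circ\sigma^0=0$ otherwise. Then (b) follows from Lemma 1(3).

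For (c), let $\mathcal P^0_\chi$ denote the spaces of Lemma 1 for $\mathcal Y=X$. Let $\mathcal S(p')$ be the span of the constants and of the $\mathcal P^0_\chi(p')$ with $\chi<4\alpha$. For $\ell'\in\mathcal R(p')$, consider the rule
$$z\circ\sigma+g\longmapsto dz(\ell'),\qquad z\in\mathcal P_\alpha(p'),\ g\in\mathcal S(p').$$
By the definition of $\mathcal R$, this is a well-defined linear functional on a finite-dimensional space of functions on $\mathcal W(p')$. It is therefore a finite combination $\nu$ of point evaluations. On a block we can take $\|\nu\|\le C|\ell'|$, with support in $W^u_C(p')$.

Use this at $p'=\varphi_{t'}p$ with $\ell'=D\Phi_{t'}\ell$. Here $t'=t+o(t)$ is a visiting time large enough that $\nu_t=(\varphi_{-t'})_*\nu$ is supported in $B_t(p)$. Then $\|\nu_t\|=O^*(e^{\alpha t})$, the measure $\nu_t$ kills $\mathcal S(p)$, and $\nu_t(z\circ\sigma)=dz(\ell)$ for $z\in\mathcal P_\alpha(p)$.

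Take $Dc>4\alpha$. By Lemma 1(2) and (3), a smooth $g$ agrees on $B_t(p)$ with an element of $\mathcal S(p)$ up to $\|g\|_{C^D}\,O^*(e^{-4\alpha t})$. This gives the second estimate.

Finally, for some $\delta>0$, we have on $\mathcal W_t(p)$
$$\Theta\circ\sigma=\Theta\circ\sigma^0+\sum_{\chi_j\ge\alpha}\partial_{z_j}\Theta(\sigma(p))\;z_j\circ\sigma+O(e^{-(\alpha+\delta)t}).$$
After applying $\nu_t$, only the terms with $\chi_j=\alpha$ survive in the limit. Their sum is $d\Theta(\ell)$. ∎

## 4. Jets of stable leaves

Let $\sigma_1=E^s$, viewed as a section of the bundle of Lagrangian subspaces of $\ker\theta$. Its vertical space consists of the symmetric maps $E^s\to E^u$, and is isomorphic to $\operatorname{Sym}^2E^u$.

For $k\ge2$, consider the bundle whose points are a $k$-jet of a $d$-dimensional submanifold of $X$, together with a $(k-1)$-jet of a positive density on it modulo constant factors. Let $\sigma_k$ be the section given by the stable leaves and their densities. Its fibre coordinates at $\eta\in W^u_{\rm loc}(p)$ are
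$$\partial_u^\gamma Y(0,\eta)\quad(1\le|\gamma|\le k),\qquad \partial_u^\gamma\log\rho(0,\eta)\quad(1\le|\gamma|\le k-1).$$
By (D), the missing value $\log\rho(0,\eta)$ is a smooth function of $\sigma_1(\eta)$.

The vertical cocycle of $\sigma_k$ is triangular, with diagonal blocks $\operatorname{Sym}^j(E^s)^*\otimes E^{cu}$ and $\operatorname{Sym}^j(E^s)^*$, $j\ge1$. So §3 applies, and all exponents lie in the additive semigroup generated by the $\lambda_i$.

Let $\alpha_k$ be the order of $\sigma_k$ along $\mathcal W$. Then $\alpha_{k+1}\le\alpha_k$. Otherwise, since $\sigma_k$ is a smooth function of $\sigma_{k+1}$, Lemma 2(a) and (b) would make every probe for $\sigma_k$ give the limit zero. The semigroup is locally finite, so $\alpha_k$ is eventually constant. Call its final value $\beta(\mathcal W)\in(0,\infty]$.

The next proposition shows that roughness of a higher jet must be visible in $E^s$ itself.

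**Proposition 3.** *Suppose $\beta=\beta(\mathcal W)<\beta'<\infty$. For almost every $p$ the following is impossible. There are a set $Q\subset W^s_{\rm loc}(p)$ of density one at $p$, and Lagrangian plane fields $g_q$ on balls of a fixed radius about $q$ in $W^u(q)$, uniformly smooth for $q\in Q$, such that*
$$\operatorname{dist}\big(E^s(H_q\eta),\,g_q(H_q\eta)\big)\le Ce^{-\beta't}$$
*for all large $t$, all $q\in Q$, and all $\eta\in\mathcal W_t(p)$.*

*Proof.* Suppose such data exist. Fix $k\ge2$ with $\alpha_k=\beta$, a nonzero vector $\ell$ in the rough space of $\sigma_k$, and a probe $\nu_t$ for $\ell$. Fix
$$0<\delta<\delta'<\min(c,\beta,\beta'-\beta),\qquad r=e^{-\delta t/k}.$$
Put
$$F=(\partial_uY,\log\rho),\qquad U(u)=\nu_t(Y(u,\cdot)),\qquad R(u)=\nu_t(F(u,\cdot)).$$
We first show that
$$|R(u_q)|\le C|U(u_q)|+Ce^{-\delta t}\qquad\text{for }q=(0,u_q)\in Q,\ |u_q|\le r. \tag{3}$$

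Let $I(u,\eta)$ list the $u$-derivatives of $(Y,\log\rho)$ of orders $0,\dots,j$, where $(j-1)\delta'>\beta'$. Expand $I$ at $u=0$ to a fixed order $K$ with $r^K\le e^{-\beta t}$, and apply Lemma 2(b) to the coefficients. This gives a smooth function $I^0$ such that, for $|u|\le r$ and $\eta\in\mathcal W_t(p)$,
$$I-I^0=O^*(e^{-\beta t}),\qquad I(u,\eta)-I(u,p)=O(e^{-\delta't}). \tag{4}$$

Write $W^{cu}_{\rm loc}(q)=\{u=u_q+\zeta_q(x)\}$, where $\zeta_q(0)=0$. Let $(x_*,u_*)$ be its intersection with $W^s_{\rm loc}(\eta)$. Then $u_*-u_q=O(e^{-\delta't})$, and this point projects along the flow to $H_q\eta$. The hypothesis and (D) give uniformly smooth functions $G_q$ with
$$F(u_*,\eta)=G_q(x_*)+O(e^{-\beta't}).$$

Given any list $I$ near $I(u_q,p)$, form the corresponding Taylor polynomials at $u_q$ and intersect the polynomial graph with $W^{cu}_{\rm loc}(q)$. Let $\Theta_q(I)$ be the value of $F-G_q$ at the intersection, with $F$ computed from these polynomials. The functions $\Theta_q$ are uniformly smooth, and by the choice of $j$,
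$$\Theta_q(I(u_q,\eta))=O(e^{-\beta't}).$$

Because $Y(\cdot,p)=0$, the first variation of the intersection point at $I(u_q,p)$ depends only on the variation $\dot Y$ of $Y(u_q)$. So the differential there has the form
$$d\Theta_q(\dot I)=\dot F-\Gamma_q\dot Y$$
with $\Gamma_q$ bounded. By (4),
$$\Theta_q(I)=\Theta_q(I^0)+d\Theta_q(I-I^0)+O^*(e^{-(\beta+\delta')t}).$$
Apply $\nu_t$. The terms that are smooth in $\eta$ contribute $O(e^{-2\beta t})$, and we obtain (3).

On the ball $|u|\le r$, the function $R$ agrees up to $O(e^{-\delta t})$ with its Taylor polynomial $T$ of some fixed large degree. For large $t$, the set $Q$ fills at least half of this ball. By the Remez inequality, the supremum of $|T|$ on the ball is at most a constant times its supremum on that subset. So (3) yields
$$\sup|R|\le C\sup|U|+Ce^{-\delta t}.$$
Also $\partial_uU$ is a component of $R$, and $U(0)=O(e^{-2\beta t})$. Thus $\sup|U|\le Cr\sup|R|+Ce^{-\delta t}$. Since $r\to0$, we get $\sup|R|=O(e^{-\delta t})$.

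The coefficients of $T$ of degree at most $k-1$ are therefore $O(e^{-\delta t}r^{1-k})$, and tend to zero. Up to factorials, they include $\nu_t$ applied to every fibre coordinate of $\sigma_k$. Hence $\ell=0$, a contradiction. ∎

The next proposition turns smoothness of jets into smoothness of holonomy. It needs no measurable estimates.

**Proposition 4.** *Let $S$ be a smooth submanifold of an unstable leaf on which every $\sigma_k$ is smooth. Then the local stable manifolds $W^s_{\rm loc}(\eta)$, of a uniform size, depend smoothly on $\eta\in S$.*

*Proof.* We show that $Y(u,\eta)$ is smooth for $\eta$ in a small ball of $S$. Fix a large $K$. In this proof, multiplicative constants may depend on $K$. The exponent $A$ may increase finitely many times, but is independent of $K$ and of the order of differentiation.

Call a family of maps indexed by $t$ *tame* if its derivatives of order $j$ are $O(e^{Ajt})$. By the chain rule, tameness is preserved by composition. It is preserved by inversion when the inverse of the first derivative is $O(e^{At})$.

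We claim that $\eta\mapsto\sigma_K(\varphi_t\eta)$ is tame up to order $K$. The degree-$K$ Taylor polynomial of $Y$ in $u$ is smooth in $(u,\eta)$ by hypothesis. Apply $\varphi_t$ to its graph. For $\eta$ within $e^{-At}$ of a given $\eta_1$, rewrite the image as a graph in the chart at $\varphi_t\eta_1$. Treat the density in the same way. These operations are tame at $u=0$. So the $K$-th derivatives in $\eta$ of the coordinates of $\sigma_K(\varphi_t\eta)$ are $O(e^{2AKt})$.

These coordinates are also $O(1)$, because stable leaves and their densities are uniformly smooth. Interpolation on balls of radius $e^{-2At}$ bounds their $j$-th derivatives by $O(e^{2Ajt})$ for $j\le K$. This proves the claim.

In exponential coordinates at $w\in X$, write $W^s_{\rm loc}(w)$ as a graph over $E^s_w$. Let $T_w$ be the graph of its degree-$K$ Taylor polynomial. It depends smoothly on $\sigma_K(w)$. The set $\varphi_tW^s_{\rm loc}(\eta)$ has diameter $O(e^{-ct})$, so it is $O(e^{-cKt})$-close in $C^1$ to a piece of $T_{\varphi_t\eta}$.

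For $K$ and $t$ large, $\varphi_{-t}T_{\varphi_t\eta}$ therefore contains the graph of a function $Y_t(\cdot,\eta)$ over a ball of uniform size, and
$$\|Y_t-Y\|_{C^0}\le Ce^{(A-cK)t}.$$
By the claim, $\|Y_t\|_{C^j}\le Ce^{Ajt}$ in the variables $(u,\eta)$ for $j\le K$. For $2j\le K$, interpolation gives
$$\|Y_{t+1}-Y_t\|_{C^j}\le Ce^{(A+2Aj-cK)t/2}.$$
For any given $j$, this is summable over integers $t$ once $K$ is large. So $Y$ is $C^j$ for every $j$. ∎

**Corollary 5.** *Along $\mathcal W=W^u$, all the $\sigma_k$ have the same order $\alpha$. If $\alpha=\infty$, then $M$ is locally symmetric.*

*Proof.* Suppose $\beta(W^u)<\beta'<\alpha_1$. Take a block $\Lambda$ on which Lemma 2(a) or (b) gives uniformly smooth approximants $g_q$ to $\sigma_1$, with error $Ce^{-\beta't}$ on $B_t(q)$. By absolute continuity, almost every $p\in\Lambda$ is a density point of $Q=\Lambda\cap W^s_{\rm loc}(p)$. Since $H_qB_t(p)\subset B_{t-C}(q)$, this contradicts Proposition 3.

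If $\alpha=\infty$, Lemma 2(a) and Proposition 4 show that local stable manifolds depend smoothly on the point of some dense weak unstable leaf. In a chart centred on that leaf, $\eta\mapsto Y(u,\eta)$ is a smooth stable holonomy. Its Jacobian is positive by absolute continuity. Thus $(u,\eta)\mapsto(Y(u,\eta),u)$ is a smooth foliation chart for $W^s$.

These charts cover $X$. So $E^s$ and $E^u=\iota_*E^s$ are smooth, and the rigidity theorem applies. ∎

## 5. The trace identity

Suppose $\alpha<\infty$. Let $\mathcal R(p)\subset\operatorname{Hom}(E^s_p,E^u_p)$ be the rough space of $E^s$ along $W^u$. Then
$$\mathcal R'(p)=\iota_*\mathcal R(\iota p)\subset\operatorname{Hom}(E^u_p,E^s_p)$$
is the rough space of $E^u$ along $W^s$ for the reversed flow. It has the same order and the same dimension.

**Proposition 6.** *For almost every $p$, $\operatorname{tr}(\ell\ell')=0$ for all $\ell\in\mathcal R(p)$ and $\ell'\in\mathcal R'(p)$.*

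*Proof.* Take a probe $\nu_t$ for $\ell$ on $B_t(p)$, and a probe $\nu'_t$ for $\ell'$ on $B'_t=\iota B_t(\iota p)\subset W^s(p)$. Fix $K$ with $c(K-1)>2\alpha$.

For $\eta\in B_t(p)$, let $I(\eta)$ list the $u$-derivatives of $(Y,\log\rho)$ at $(0,\eta)$ of orders $0,\dots,K$. This list records the base point $\eta$ and the jets of $W^s(\eta)$ and $b$ there. For $\xi\in B_t'$, let $I'(\xi)$ be the analogous list for $W^u(\xi)$ and $a$. By Corollary 5 and Lemma 2(b),
$$I=I_0+\Delta,\qquad I'=I_0'+\Delta',\qquad \Delta,\Delta'=O^*(e^{-\alpha t}).$$
Here $I_0,I'_0$ are smooth, and the base-point components of $\Delta,\Delta'$ vanish.

Arbitrary lists $I,I'$ near $I(p),I'(p)$ define two polynomial graphs carrying $d$-vector fields $b_I$ and $a_{I'}$. Saturate the second graph by the flow, and extend $a_{I'}$ by the rule $D\varphi_sa=e^{hs}a\circ\varphi_s$. The result meets the first graph transversally at a single nearby point $w$. Set
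$$\Xi(I,I')=\log|\omega^d(a_{I'}\wedge b_I)(w)|.$$
This is a smooth function. Identity (1) at the point $W^s_{\rm loc}(\eta)\cap W^{cu}_{\rm loc}(\xi)$ gives
$$\Xi(I(\eta),I'(\xi))=O(e^{-c(K-1)t}).$$

Let $\mathcal H$ be the mixed second derivative of $\Xi$ at $(I(p),I'(p))$. For some $\delta>0$,
$$\Xi(I,I')=\Xi(I_0,I')+\Xi(I,I_0')-\Xi(I_0,I_0')+\mathcal H(\Delta,\Delta')+O(e^{-(2\alpha+\delta)t}).$$
Integrate against $\nu_t\otimes\nu'_t$. The left side and the error term tend to zero. Each of the first three terms on the right is uniformly smooth in at least one of $\eta,\xi$, so it contributes $O^*(e^{-2\alpha t}e^{\alpha t})$. Hence
$$\mathcal H(\nu_t\Delta,\nu'_t\Delta')\to0. \tag{5}$$

It remains to compute $\mathcal H$ on variations that fix both base points at $p$. For these, $w=p$. Modulo the flow direction, the two tangent planes are the graphs of maps $N(I):E^s_p\to E^u_p$ and $N'(I'):E^u_p\to E^s_p$. Therefore
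$$\Xi(I,I')=\log\det(1-N(I)N'(I'))+(\text{a function of }I)+(\text{a function of }I').$$
Both $N$ and $N'$ vanish at the reference lists, so on these variations
$$\mathcal H(\dot I,\dot I')=-\operatorname{tr}\big(dN(\dot I)\,dN'(\dot I')\big).$$

Extend $N$ to a smooth function of the base point and the tangent plane. By Lemma 2(c),
$$dN(\nu_t\Delta)=\nu_t(N\circ I)+o(1)\to\ell.$$
Likewise $dN'(\nu_t'\Delta')\to\ell'$. So (5) gives $\operatorname{tr}(\ell\ell')=0$. ∎

For $w\in E^u$, identify $w^2\in\operatorname{Sym}^2E^u$ with the map $v\mapsto\omega(w,v)w$, and do the same for $w'\in E^s$. Then
$$\operatorname{tr}(w^2w'^2)=-\omega(w,w')^2. \tag{6}$$
So the trace is a perfect invariant pairing of $\operatorname{Sym}^2E^u$ with $\operatorname{Sym}^2E^s$. It pairs Oseledets spaces of opposite exponents perfectly.

**Proof of Theorem B.** Suppose the entropies are equal. By hypothesis, every Oseledets space of $\operatorname{Sym}^2E^u$ is a line. If $\alpha<\infty$, then $\mathcal R$ and $\mathcal R'$ are the lines of exponents $\alpha$ and $-\alpha$. They pair nontrivially, contrary to Proposition 6.

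So $\alpha=\infty$, and $M$ is locally symmetric by Corollary 5. But a negatively curved locally symmetric space of dimension at least 3 has $\lambda_1=\lambda_2$, contrary to the hypothesis. ∎

## 6. Proof of Theorem A

Let $n=3$. If $\lambda_1<\lambda_2$, the sums $2\lambda_1$, $\lambda_1+\lambda_2$, $2\lambda_2$ are distinct. So Theorem B gives $\lambda_1=\lambda_2=\lambda$.

By Corollary 5 it suffices to prove $\alpha=\infty$, since a negatively curved locally symmetric 3-manifold has constant curvature. Assume instead that $\alpha<\infty$. Then $\alpha=2\lambda$, the only exponent of $\operatorname{Sym}^2E^u$. Proposition 6 gives $2\dim\mathcal R\le3$, so $\mathcal R$ is a line.

Below, *good* points form a set of full measure, invariant under the flow and the flip, on which the almost-everywhere statements already proved hold.

### Step 1. Affine coordinates

The differential identifies $\mathcal P^0_\lambda(p)$ with $(E^u_p)^*$, because higher jets have exponents at least $2\lambda$. This gives smooth maps $\kappa_p:W^u(p)\to E^u_p$ with
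$$\kappa_p(p)=0,\qquad D_p\kappa_p=\mathrm{Id},\qquad \kappa_{\varphi_tp}\circ\varphi_t=D\varphi_t\circ\kappa_p.$$
By recurrence to a block, $\kappa_p$ is a global diffeomorphism, and $B_t(p)$ lies between two balls of radius $e^{-\lambda t+o(t)}$.

For good $p,p'$ on the same leaf, the transition map $\kappa_{p'}\kappa_p^{-1}$ is affine. To see this, conjugate it to the transition map at a time $-t$ when both orbits lie in a block. Its second derivative on a fixed compact set is then $O^*(e^{\lambda t}e^{-2\lambda t})$, and so is zero.

### Step 2. The roughness depends on one coordinate

Let $\ell$ span $\mathcal R(p)$. Choose fibre coordinates $z_1,z_2,z_3\in\mathcal P_{2\lambda}(p)$ such that $z_1\circ\sigma_1$ and $z_2\circ\sigma_1$ are smooth and $dz_3(\ell)=1$. Use the coordinate $v=\kappa_p$ on $W^u(p)$, and put $f=z_3\circ\sigma_1$.

By Lemma 1(3), $f=O(|v|^{7/4})$. Hence for every smooth $\Theta$,
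$$\Theta\circ\sigma_1=(\text{a polynomial of degree}\le2)+d\Theta(\ell)f+O(\|\Theta\|_{C^3}|v|^{11/4}). \tag{7}$$

Choose the chart of §2 with $x=(x_0,x_1,x_2)$, such that $\partial_{x_0}$ generates the flow and $(x_1,x_2)=v$ on $W^u_{\rm loc}(p)=\{x_0=0,\ u=0\}$. Write $d\mu=m\,dx\,du$. The conditional densities on stable leaves are proportional to $\rho$. So for a test function $\psi$ and small $u$,
$$\int\psi(x)\,m(x,u)\,dx=\int\psi(Y(u,\eta))\,\frac{\rho(u,\eta)}{\rho(0,\eta)}\,m(\eta,0)\,d\eta .$$
Differentiate in $u_j$ at $u=0$. The functions $m$, $\partial_uY$ and $\partial_u\log\rho$ are independent of $x_0$. We obtain, as distributions on $W^u_{\rm loc}(p)$,
$$\sum_{i=1}^2\partial_{x_i}\big(m\,\partial_{u_j}Y^i\big)=m\,\partial_{u_j}\log\rho-\partial_{u_j}m. \tag{8}$$

The right side of (8) is a smooth function of $\sigma_2$. By Corollary 5, it is an affine function plus $O(|v|^{7/4})$. On the left side, (7) applies to $m\,\partial_{u_j}Y^i$, with $d\Theta(\ell)=m(p)\ell^i_j$.

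Test (8) against a function $\psi(v)$ that is supported in $|v|\le r$ and orthogonal to affine functions. For small $r$ and $w\in\operatorname{im}\ell$, this gives
$$\Big|\int f\,\partial_w\psi\,dv\Big|\le C|w|\,r^{19/4}\|D\psi\|_\infty.$$
By (7) again, for every $z\in\mathcal P_{2\lambda}(p)$,
$$\Big|\int (z\circ\sigma_1)\,\partial_w\psi\,dv\Big|\le C\|z\|\,|w|\,r^{19/4}\|D\psi\|_\infty. \tag{9}$$

Now fix any $\psi\in C_c^\infty(E^u_p)$ orthogonal to affine functions. Transport $z_3$, $w$ and $\psi$ to $\varphi_{-t}p$, at times when this point lies in a block for (9). Put $\varrho=e^{-\lambda t}$. Up to factors $e^{o(t)}$, the quantities $\|z\|$, $|w|$, $r$, $\|D\psi\|_\infty$ become $\varrho^{-2}$, $\varrho$, $\varrho$, $\varrho^{-1}$. The change of variables contributes $\varrho^{-2}$. Thus
$$\int f\,\partial_w\psi\,dv=O^*(\varrho^{3/4}),$$
and this integral is zero. So $\partial_wf$ is affine for every $w\in\operatorname{im}\ell$.

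If $\ell$ had rank two, $f$ would be a polynomial. By the definition of $\mathcal R$, this contradicts $dz_3(\ell)=1$. So $L_p=\operatorname{im}\ell$ is an invariant line field.

Let $y_p$ be $\kappa_p$ followed by a unit linear form with kernel $L_p$. Integrating along $L_p$ gives
$$f=(\text{a polynomial})+f_p(y_p),\qquad f_p(y)=O(|y|^{7/4}).$$
Consequently there is a smooth map $G_p$ such that, near $p$ in $W^u(p)$,
$$E^s(\eta)=G_p\big(\eta,f_p(y_p(\eta))\big). \tag{10}$$
From now on put $\mathcal W(p)=\kappa_p^{-1}(L_p)$. By (10), $E^s$ is smooth along $\mathcal W(p)$ near $p$.

### Step 3. The lines are parallel

Let $p'\in W^u(p)$ be good and close to $p$. By Step 1, $\kappa_p\mathcal W(p')$ is an affine line. Suppose it is transverse to $L_p$. Since $E^s$ is smooth along it near $p'$, the function $f_p$ is smooth near $y_p(p')$. By (10), $E^s$ is then smooth near $p'$ in the whole leaf. This contradicts Lemma 2(c) at $p'$.

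So the two lines are parallel. By backward recurrence this holds for any two good points on a leaf. In particular, $y_{p'}$ is an affine function of $y_p$.

Put $L'_p=D\iota\,L_{\iota p}\subset E^s_p$. At the good points of a stable leaf, $L'$ is parallel, so it agrees with a smooth line field on that leaf. By Proposition 6 and (6), $L$ is the $\omega$-annihilator of $L'$ in $E^u$. Since $E^u$ is Hölder, there is $\delta\in(0,1)$ such that
$$\angle(L_p,L_q)\le C(p)\,d(p,q)^\delta\qquad\text{for good }p\text{ and good }q\in W^s_{\rm loc}(p). \tag{11}$$
We take $\delta$ to be also a Hölder exponent of the Anosov splitting.

### Step 4. Holonomy preserves the lines to first order

Parametrize $\mathcal W(p)$ by $\gamma_p(s)=\kappa_p^{-1}(sw)$, where $w\in L_p$ is a unit vector. For good $p$ and good $q\in W^s(p)$, put
$$k_{pq}(s)=y_q(H_q\gamma_p(s)).$$
We claim that $k_{pq}'(0)=0$.

Given small $s$, choose $t$ such that $p_t=\varphi_tp$ and $q_t=\varphi_tq$ lie in a block and $|s|=\varrho^{2+o(1)}$, where $\varrho=e^{-\lambda t}$. Put $\eta_t=\varphi_t\gamma_p(s)$ and $\eta'_t=\varphi_tH_q\gamma_p(s)$. These four points are within $O^*(\varrho)$ of each other. In a chart,
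$$(\eta'_t-q_t)-(\eta_t-p_t)=(\eta'_t-\eta_t)-(q_t-p_t).$$
The left side lies within $O^*(\varrho^{1+\delta})$ of $E^u_{p_t}$. The right side lies within the same distance of $E^{cs}_{p_t}$. So both are $O^*(\varrho^{1+\delta})$.

By (11), $\kappa_{q_t}(\eta'_t)$ is therefore within $O^*(\varrho^{1+\delta})$ of $L_{q_t}$. Flowing back gives $k_{pq}(s)=O^*(\varrho^{2+\delta})=o(s)$, as claimed.

We restate this on the sphere at infinity. In the universal cover, forward endpoints identify $W^u(p)$ with $\partial\widetilde M\setminus\{\xi\}$, where $\xi$ is the backward endpoint of $p$. By absolute continuity, all leaves give the same Lebesgue measure class on $\partial\widetilde M$. The Liouville class on pairs of endpoints is the product class.

By Steps 1 and 3, for almost every $\xi$ the set $\partial\widetilde M\setminus\{\xi\}$ is an affine plane. It carries a nonconstant affine function $y_\xi$, defined up to an affine change of its values. Call its level sets *$\xi$-lines*. The claim and Fubini's theorem give:

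**(T)** *For almost every $(\xi,\xi')$, the restriction of $y_{\xi'}$ to almost every $\xi$-line has derivative zero almost everywhere.*

A continuous function with this property need not be constant. The next step supplies the missing regularity.

### Step 5. All jets are smooth along the lines

We show that $\beta(\mathcal W)=\infty$. Otherwise $\beta(\mathcal W)=N\lambda$ for an integer $N\ge1$.

Fix a block $\Lambda$ on which the maps $\kappa_q$, $G_q$ and the bound on $f_q$ are uniform. We first show that, for almost every $p$, there are polynomials $P_{pq}$ of degree less than $N$ with
$$|k_{pq}(s)-P_{pq}(s)|\le C|s|^{N-1/4} \tag{12}$$
for small $s$, uniformly in $q\in\Lambda\cap W^s_{\rm loc}(p)$.

Fix a small $\varepsilon>0$, and then $K$ with $cK\varepsilon>N$. By Lemma 2(b) there is a block of points $p'$ at which $\sigma_K|_{\mathcal W(p')}$ is within $C\,d(\cdot,p')^{N-\varepsilon}$ of a uniformly smooth section. Given a small $r$, choose $\tau=(\varepsilon+o(1))|\log r|$ with $\varphi_\tau p$ in this block.

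Let $\eta=\gamma_p(s)$ with $|s|\le r$. The point $\varphi_\tau H_q\eta$ is found by intersecting $W^s_{\rm loc}(\varphi_\tau\eta)$ with $W^{cu}_{\rm loc}(\varphi_\tau q)$, and projecting along the flow to $W^u(\varphi_\tau q)$. The intersection is within $O(e^{-c\tau})$ of $\varphi_\tau\eta$. Replace the stable leaf by the polynomial graph given by the smooth approximation to $\sigma_K$. This moves the intersection by at most
$$C\big(e^{-cK\tau}+(e^{A\tau}r)^{N-\varepsilon}\big).$$

Flow back and apply $y_q$. We obtain a smooth function $\tilde k$ on $[-r,r]$ with
$$|k_{pq}-\tilde k|\le Cr^{N-A'\varepsilon},\qquad \|\tilde k\|_{C^N}\le Cr^{-A'\varepsilon},$$
where $A'$ depends only on $N$ and the flow. Choose $\varepsilon$ with $A'\varepsilon\le1/4$.

The Taylor polynomial of $\tilde k$ of degree $N-1$ then approximates $k_{pq}$ on $[-r,r]$ within $Cr^{N-1/4}$. The coefficients of degree $j$ obtained at the scales $r$ and $r/2$ differ by $O(r^{N-j-1/4})$. They converge along dyadic scales, and (12) follows.

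Next we show that $P_{pq}=0$ for almost every pair $(p,q)$. We use a classical argument of Marcinkiewicz and Zygmund. The case $N=1$ is trivial, so let $N\ge2$.

Let $k$ be the restriction of $y_{\xi'}$ to a typical $\xi$-line, for typical $(\xi,\xi')$. By (12), flow invariance and (T), at almost every $s_0$ there is a polynomial $P_{s_0}$ of degree less than $N$ with
$$k(s)-P_{s_0}(s)=O(|s-s_0|^{N-1/4}),\qquad P_{s_0}'(s_0)=0.$$
Split these points into countably many sets on which the constant and the range of this estimate are uniform. For nearby $s_0,s_1$ in one such set, $P_{s_0}-P_{s_1}$ is $O(|s_1-s_0|^{N-1/4})$ on the segment between them. Hence
$$P_{s_0}'(s_1)=O(|s_1-s_0|^{N-5/4}).$$
Since $\deg P'_{s_0}\le N-2$, the polynomial $P_{s_0}$ is constant whenever $s_0$ is not isolated in its set. This covers almost every $s_0$. By Fubini's theorem and $k_{pq}(0)=0$, we get $P_{pq}=0$ for almost every $(p,q)$.

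Now put $g_q=G_q(\cdot,0)$. By (10) and (12), for almost every $p$ and almost every $q\in\Lambda\cap W^s_{\rm loc}(p)$,
$$\operatorname{dist}\big(E^s(H_q\gamma_p(s)),\,g_q(H_q\gamma_p(s))\big)\le C|s|^{\frac74(N-\frac14)}\le C|s|^{N+5/16}.$$
On $\mathcal W_t(p)$ this is $O(e^{-(N+1/4)\lambda t})$. Almost every $p\in\Lambda$ is a density point of $\Lambda\cap W^s_{\rm loc}(p)$, so this contradicts Proposition 3. Therefore $\beta(\mathcal W)=\infty$.

### Step 6. Conclusion

By Lemma 2(a) and Proposition 4, local stable manifolds depend smoothly on the point of $\varphi_t\mathcal W(p)$, for almost every $p$ and every $t$. Near any given point, a weak stable holonomy between unstable leaves becomes a local holonomy after flowing forward. So for almost every $(\xi,\xi')$, the function $y_{\xi'}$ is smooth on almost every $\xi$-line. Here we discard the single $\xi$-line through $\xi'$.

By (T), $y_{\xi'}$ is constant on almost every $\xi$-line. Each $\xi$-line is properly embedded in $\partial\widetilde M\setminus\{\xi\}$, so it tends to $\xi$ at both ends. Since $y_{\xi'}$ is continuous at $\xi$, the constant is always $y_{\xi'}(\xi)$.

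Thus the nonconstant affine function $y_{\xi'}$ is constant almost everywhere, which is absurd. Hence $\alpha=\infty$, and Theorem A follows. ∎

## References

[BCG] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).

[BFL] Y. Benoist, P. Foulon, F. Labourie, *Flots d'Anosov à distributions stable et instable différentiables*, J. Amer. Math. Soc. 5 (1992).

[CNS] C. Connell, T. Nguyen, R. Spatzier, *Hyperbolic rank rigidity for manifolds of 1/4-pinched negative curvature*, Ergodic Theory Dynam. Systems 40 (2020).

[DLVY] J. De Simoi, M. Leguil, K. Vinhage, Y. Yang, *Entropy rigidity for 3D conservative Anosov flows and dispersing billiards*, Geom. Funct. Anal. 30 (2020).

[EPZ] A. Eskin, R. Potrie, Z. Zhang, *Geometric properties of partially hyperbolic measures and applications to measure rigidity*, preprint (2023).

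[FH] T. Fisher, B. Hasselblatt, *Hyperbolic Flows*, European Mathematical Society, 2019.

[FK] R. Feres, A. Katok, *Anosov flows with smooth foliations and rigidity of geodesic flows on three-dimensional manifolds of negative curvature*, Ergodic Theory Dynam. Systems 10 (1990).

[Fl] L. Flaminio, *Local entropy rigidity for hyperbolic manifolds*, Comm. Anal. Geom. 3 (1995).

[Fo1] P. Foulon, *Feuilletages des sphères et dynamiques Nord-Sud*, C. R. Acad. Sci. Paris Sér. I 318 (1994).

[Fo2] P. Foulon, *Entropy rigidity of Anosov flows in dimension three*, Ergodic Theory Dynam. Systems 21 (2001).

[Ha] U. Hamenstädt, *Invariant two-forms for geodesic flows*, Math. Ann. 301 (1995).

[Hu] T. Humbert, *Katok's entropy conjecture near real and complex hyperbolic metrics*, arXiv:2409.11197.

[Ka] A. Katok, *Entropy and closed geodesics*, Ergodic Theory Dynam. Systems 2 (1982).

[KS] B. Kalinin, V. Sadovskaya, *Normal forms for non-uniform contractions*, J. Mod. Dyn. 11 (2017).

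[Me] K. Melnick, *Non-stationary smooth geometric structures for contracting measurable cocycles*, Ergodic Theory Dynam. Systems 39 (2019).

[TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).
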